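\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Spacetime Harmonic Functions and Closed Universes]{Spacetime Harmonic Functions and the Topology of Nonsingular Closed Universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a singularity theorem for spatially closed 4-dimensional spacetimes which requires only the dominant energy condition. If such a spacetime is globally hyperbolic and null geodesically complete, then its Cauchy surfaces are finitely covered by $S^3$, $S^2\times S^1$, or $T^3$, and in the last case it is a quotient of Minkowski space. All of these topologies occur. No expansion hypothesis, generic condition, or asymptotic assumption is made. The result follows from a statement about initial data: apart from the exceptions above, a closed initial data set satisfying the dominant energy condition has a covering space containing a surface to which Penrose's theorem applies. The proof is based on the spacetime harmonic functions of Hirsch, Kazaras, and Khuri, together with the level sets of a circle valued solution to a degenerate form of their equation.
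\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $(\mathcal{M},\mathbf{g})$ be a smooth connected 4-dimensional globally hyperbolic spacetime with closed Cauchy surfaces, and let $G$ be its Einstein tensor. A spacelike Cauchy surface $M$ with future unit normal $\mathbf{n}$ inherits a metric $g$ and a second fundamental form $k(X,Y)=\mathbf{g}(\nabla^{\mathbf{g}}_X\mathbf{n},Y)$. The energy and momentum densities of the initial data set $(M,g,k)$ are
\begin{equation}
\mu=\frac12\left(R_g+(\Tr_g k)^2-|k|^2\right),\qquad J=\dv_g\left(k-(\Tr_g k)g\right).
\end{equation}
The spacetime satisfies the \emph{dominant energy condition} if $G(X,Y)\geq0$ for all future causal vectors $X,Y$. Any cosmological constant is regarded as part of $G$, so that nonnegative values are allowed. This condition implies the null energy condition, namely $G(X,X)\geq 0$ for null $X$. It also implies $\mu\geq|J|$ on each slice, which is what is meant by the dominant energy condition for initial data. The following theorem determines which closed universes can obey it without being singular.

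\begin{theorem}\label{spacetime}
Let $(\mathcal{M},\mathbf{g})$ be a 4-dimensional globally hyperbolic spacetime with closed Cauchy surface $M$, satisfying the dominant energy condition. If it is null geodesically complete, then $M$ is finitely covered by $S^3$, $S^2\times S^1$, or $T^3$, and in the last case $(\mathcal{M},\mathbf{g})$ is a quotient of Minkowski space. Conversely, each closed 3-manifold with such a cover is a Cauchy surface of a geodesically complete spacetime satisfying the dominant energy condition.
\end{theorem}

The classical singularity theorems for closed universes rest on the strong energy condition. Hawking \cite{Hawking} combined it with an everywhere expanding slice, and Hawking and Penrose \cite{HawkingPenrose} combined it with a generic condition on the curvature. Bartnik's splitting conjecture \cite{Bartnik1} is the rigid form of the latter result. The strong energy condition fails, however, in vacuum with a positive cosmological constant, and for the scalar fields used to model inflation. In his problem list \cite{Bartnik2}, Bartnik asked for a singularity theorem which assumes the dominant energy condition instead. The example of de Sitter space shows that topology must then play a role. Penrose's theorem \cite{Penrose} needs only the null energy condition, but it requires a trapped surface and a noncompact Cauchy surface.

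Previous results in this direction place a hypothesis on the expansion of the universe. Andersson and Galloway \cite{AnderssonGalloway} restricted the topology of spacetimes with a de Sitter-like conformal infinity. The closest work to the present article is that of Galloway and Ling \cite{GallowayLing}. Assuming the null energy condition and a Cauchy surface with $k$ positive definite, they showed that either $M$ is a spherical space form or the spacetime is past null incomplete. Ling, Rossdeutscher, Simon, and Steinbauer \cite{LRSS} relaxed the hypothesis to 2-convexity of $k$, at the cost of further exceptional cases. In both papers a minimal surface is found in a covering space, and the sign of $k$ shows that it is (weakly) trapped. One may also simply assume the null generic condition, since for infinite $\pi_1(M)$ a limit curve argument gives a null line in the universal cover. That assumption cannot be checked on initial data in general, and gives no information about the spacetimes which violate it.

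The purpose of this article is to find trapped surfaces with no hypothesis on $k$ beyond $\mu\geq|J|$. Let $\Sigma$ be an embedded surface with unit normal $\nu$, mean curvature $H=\dv_\Sigma\nu$, and null expansion
\[
\theta=H+\Tr_\Sigma k .
\]
It is a \emph{marginally outer trapped surface} (MOTS) if $\theta=0$. The side into which $\nu$ points is called the outside. A closed connected separating surface in a connected covering space of $M$ will be called a \emph{Penrose surface} if either $\theta<0$ and its outside has noncompact closure, or $\theta>0$ and its inside has noncompact closure. Under the null energy condition, the first possibility forces future null incompleteness of any globally hyperbolic spacetime having this cover as a Cauchy surface \cite{Penrose}, \cite[Theorem 7.1]{AMS}. The second is its time reverse. We call the data \emph{untrapped} if no covering space contains a Penrose surface.

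\begin{theorem}\label{main}
Let $(M,g,k)$ be a smooth closed connected 3-dimensional initial data set with $\mu\geq|J|$. If the data are untrapped, then one of the following holds.
\begin{enumerate}
\item $M$ is finitely covered by $S^3$ or $S^2\times S^1$.
\item $M$ is finitely covered by $T^3$, $\mu=|J|=0$, and the universal cover admits an isometric immersion into Minkowski space with second fundamental form $k$.
\end{enumerate}
\end{theorem}

This is a counterpart for closed universes of the theorem of Eichmair, Galloway, and Pollack \cite{EGP} on asymptotically flat data. The difficulty is that MOTS cannot be found by minimizing in a homology class, and a closed slice offers no barriers. We follow the idea of Hirsch, Kazaras, and Khuri \cite{HKK}, who extended Stern's method \cite{Stern} by replacing MOTS with the level sets of a function. Their equation is obtained by tracing the spacetime Hessian
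\begin{equation}
\bar\nabla^2u=\nabla^2u+k|\nabla u|,
\end{equation}
and it can be solved without barriers or energy conditions. We use two such traces. The trace over the level sets leads to a degenerate equation, which we solve for a circle valued function. In untrapped data its level sets converge either to a nonseparating MOTS, or to noncompact surfaces which spiral onto tori. The full trace defines \emph{spacetime harmonic functions}. Their integral formula shows that the limiting surfaces are marginally trapped, confines the spiraling, and provides the parallel null vectors behind conclusion (2).

Several other ideas are borrowed. The degenerate equation is treated with the regularization of Jang's equation due to Schoen and Yau \cite{SchoenYau}, and with Eichmair's use of almost minimizing boundaries \cite{Eichmair}. Surfaces of prescribed null expansion appear in \cite{LLU}. Ordering surfaces by deck transformations, and studying the gaps in the resulting family, goes back to Moser and Bangert \cite{Moser,Bangert}. The local foliations in Section \ref{sec2} and their continuation are modeled on \cite{Galloway,EGM}.

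Only one slice needs to satisfy the dominant energy condition in order to obtain a singularity.

\begin{cor}\label{cor}
Let $(\mathcal{M},\mathbf{g})$ be a 4-dimensional globally hyperbolic spacetime satisfying the null energy condition, with a closed spacelike Cauchy surface $M$ on which $\mu\geq|J|$. Suppose that $M$ is not finitely covered by $S^3$ or $S^2\times S^1$. If it is finitely covered by $T^3$, suppose also that $\mu$ is not identically zero. Then $(\mathcal{M},\mathbf{g})$ is future or past null geodesically incomplete.
\end{cor}

In contrast with \cite{GallowayLing,LRSS}, the time direction of the incompleteness is not specified, as the hypotheses are invariant under time reversal. We do not know whether the null energy condition alone suffices for the topological conclusion of Theorem \ref{spacetime}.

\section{Untrapped Initial Data}\label{sec2}

In this section we show that a single nonseparating MOTS in untrapped data forces the manifold to fiber over the circle. No energy condition is needed for this. Until Section \ref{sec6} the manifold $M$ is closed, connected, and oriented. Notice that being untrapped is inherited by finite covers. It is also preserved when $k$ is replaced by $-k$, and reversing $\nu$ at the same time changes the sign of $\theta$. This symmetry exchanges inside and outside, and will be used to shorten several arguments.

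The linearization of $\theta$ at a MOTS, under a normal variation $\varphi\nu$, is
\begin{equation}\label{L}
L\varphi=-\Delta_\Sigma\varphi+2\langle X,\nabla\varphi\rangle+\left(K-\mu-J(\nu)-\tfrac12|II+k_\Sigma|^2+\dv_\Sigma X-|X|^2\right)\varphi .
\end{equation}
Here $K$ is the Gauss curvature, $II$ is the second fundamental form, $k_\Sigma$ is the restriction of $k$, and $X$ is the tangential part of $k(\nu,\cdot)$. On a closed connected MOTS, $L$ has a real simple principal eigenvalue with a positive eigenfunction, which is shared by its adjoint \cite{AMS}. The surface is \emph{stable} if $L\varphi\geq0$ for some $\varphi>0$. The following known facts will be used.

\begin{enumerate}
\item[(F1)] Suppose that $\Sigma$ and $\Sigma'$ have the same normal at a common point, and that $\Sigma'$ lies locally on the outer side of $\Sigma$. Then $\theta'\leq\theta$ at that point. If both are MOTS, they agree nearby. This is the maximum principle.
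\item[(F2)] A closed connected surface with $\theta\leq0$ and $\theta\not\equiv0$ can be perturbed to one with $\theta<0$ \cite[Lemma 5.2]{AM1}.
\item[(F3)] Closed stable MOTS lying in a fixed compact subset of the interior of an initial data set have uniformly bounded second fundamental form \cite{AM2}. Thus a sequence of connected ones with bounded area subconverges smoothly to a closed connected immersed MOTS.
\item[(F4)] Let $B$ be a compact initial data set whose boundary is the disjoint union of two nonempty closed surfaces $\partial_\pm B$. Suppose that $\theta<0$ on $\partial_-B$ for the normal pointing into $B$, and $\theta>0$ on $\partial_+B$ for the normal pointing out of $B$. Among compact regions bounded by $\partial_-B$ and a closed interior surface with $\theta\leq0$ for the outward normal, there is one which contains all the others. Its interior boundary is a smooth embedded MOTS, possibly disconnected \cite[Theorem 7.3]{AM1}.
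\end{enumerate}

\begin{lemma}\label{local}
A closed connected MOTS $\Sigma$ has a neighborhood foliated by normal graphs $\Sigma_t$, with $\Sigma_0=\Sigma$ and $t$ increasing outwards, such that on each leaf $\theta$ is everywhere positive, everywhere negative, or identically zero.
\end{lemma}

\begin{proof}
Let $\lambda$ and $\varphi>0$ be the principal eigenvalue and eigenfunction. If $\lambda\neq0$ use the graphs of $t\varphi$, on which $\theta=t\lambda\varphi+O(t^2)$. If $\lambda=0$, then $\ker L$ is spanned by $\varphi$ and the kernel of the adjoint is spanned by a positive function. Hence the map $(f,c)\mapsto(\theta(\operatorname{graph}f)-c,\int_\Sigma f)$, from $C^{2,a}(\Sigma)\times\R$ to $C^{0,a}(\Sigma)\times\R$, has invertible derivative at the origin. The preimages $(f_t,c_t)$ of $(0,t)$ give graphs with constant $\theta$, and $\partial_tf_t|_{t=0}$ is a positive multiple of $\varphi$.
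\end{proof}

A closed connected two-sided surface in a covering space of $M$ will be called \emph{essential} if it does not bound a compact region.

\begin{lemma}\label{essential}
Let $\Sigma$ be an essential surface in a cover of an untrapped initial data set. If $\theta\leq0$ or $\theta\geq0$ on $\Sigma$, then $\Sigma$ is a MOTS and it has a neighborhood foliated by MOTS.
\end{lemma}

\begin{proof}
If $\Sigma$ separates, both sides have noncompact closure. If it does not, then it lifts to a surface with this property in the infinite cyclic cover dual to it. In either case $\theta$ cannot have a strict sign. Thus $\theta\equiv0$ by (F2) and symmetry. The leaves in Lemma \ref{local} are essential as well, so they are MOTS.
\end{proof}

Such a foliation is locally unique. Indeed, consider a closed connected MOTS in the foliated neighborhood whose normal is close to that of the leaves. Applying (F1) where the leaf parameter is largest shows that it is a leaf.

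\begin{prop}\label{fiber}
If $(M,g,k)$ is untrapped and $\Sigma\subset M$ is a closed connected nonseparating MOTS, then $M$ cut along $\Sigma$ is diffeomorphic to $\Sigma\times[0,1]$.
\end{prop}

\begin{proof}
Pass to the infinite cyclic cover dual to $\Sigma$. Let $\Sigma_0$ be a lift, and let $\tau$ be the generator of the deck group for which $\tau\Sigma_0$ lies outside $\Sigma_0$. Denote by $N$ the compact region between these two surfaces. The foliation by MOTS near $\Sigma_0$ has a unique maximal continuation in $N$, and if $\tau\Sigma_0$ is a leaf we are finished. Assume that it is not. By (F1) no leaf meets $\tau\Sigma_0$, and by Lemma \ref{essential} there is no last leaf. So the leaves $\Sigma_t$, $0\leq t<t_*$, fill a relatively open subset $U$ of $N$.

We first find a smooth surface in $\overline U\setminus U$. Let $B$ be the region between $\tau^{-1}\Sigma_0$ and $\tau^2\Sigma_0$. Choose $f\in C^\infty(B)$ which vanishes on $\overline U$, is negative on the inside of $\Sigma_0$, and is positive elsewhere. The null expansion for the data $(g,k+fg)$ is $\theta+2f$, so (F4) applies to these data. The resulting region $\mathcal{T}$ contains $U$ and the part of $B$ inside $\Sigma_0$. On its interior boundary we therefore have $\theta=-2f\leq0$. This boundary is homologous to $\Sigma_0$, so it has an essential component $C$. By Lemma \ref{essential}, $C$ is a MOTS for the original data. Hence $f=0$ on $C$, and $C\subset\overline U\setminus U$.

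Each $\Sigma_t$ is stable, since the lapse of the foliation is a positive solution of $L\varphi=0$. The unit normal of the foliation satisfies $\dv\nu=-\Tr_{\Sigma_t}k$, so the divergence theorem bounds the areas of the leaves. By (F3), there are $t_j\to t_*$ such that $\Sigma_{t_j}$ converges to a connected immersed MOTS contained in $\mathcal T$. Fix $p\in C$ and let $p_j\in\Sigma_{t_j}$ be a closest point to $p$. Then $p_j\to p$, so the limit is tangent to $C$ at $p$. The normal at $p_j$ points towards $p$ and $p_j\in\mathcal{T}$, so these normals converge to the normal of $C$. By (F1) and connectedness, the limit immersion is a covering of $C$. For large $j$, the surface $\Sigma_{t_j}$ is then a leaf of the foliation by MOTS around $C$. The foliation therefore continues up to $C$, contradicting $C\cap U=\emptyset$.
\end{proof}

\section{The Integral Formula on Bands}\label{sec3}

A function is spacetime harmonic if $\Tr_g\bar\nabla^2u=0$, that is
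\begin{equation}\label{shf}
\Delta u+(\Tr_gk)|\nabla u|=0 .
\end{equation}
On a compact oriented initial data set $\Omega$ with boundary, the Dirichlet problem has a solution in $C^{2,a}$, $0<a<1$ \cite[Section 4.1]{HKK}. The lower order term may be viewed as linear with bounded coefficients, so the strong maximum principle and the Hopf lemma hold. Almost every value of $u$ is regular \cite[Remark 3.3]{HKK}. If $\nabla u\neq0$ on $\partial\Omega$ and $\upsilon$ is the outward normal, then \cite[Proposition 3.2]{HKK} states that
\begin{equation}\label{formula}
\int_{\partial\Omega}\left(\partial_\upsilon|\nabla u|+k(\nabla u,\upsilon)\right)dA\geq\int_{\min u}^{\max u}\int_{u^{-1}(t)}\left(\frac{|\bar\nabla^2u|^2}{2|\nabla u|^2}+\mu+J(\nu)-K\right)dA\,dt,
\end{equation}
where $\nu=\nabla u/|\nabla u|$.

The next result is close to the rigidity theorem of Eichmair, Galloway, and Mendes \cite{EGM}, and similar uses of \eqref{formula} on bands may be found in \cite{HKKZ}. It is the function $u$ itself that will be needed below.

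\begin{prop}\label{band}
Let $\Omega=\Sigma\times[0,1]$, where $\Sigma$ is a closed connected oriented surface of positive genus, carry initial data with $\mu\geq|J|$. Orient the normals of both boundary components in the direction of increasing second coordinate. Suppose that $\theta\leq0$ on $\Sigma\times\{0\}$ and $\theta\geq0$ on $\Sigma\times\{1\}$. Then $\Sigma$ is a torus and both boundary components are MOTS. Moreover there is a smooth function $u$, equal to $i$ on $\Sigma\times\{i\}$ for $i=0,1$, such that on all of $\Omega$
\begin{equation}\label{rigid}
\nabla u\neq0,\qquad\bar\nabla^2u=0,\qquad\mu+J(\nu)=0 .
\end{equation}
\end{prop}

\begin{proof}
Solve \eqref{shf} with the stated boundary values. Then $0<u<1$ in the interior, and on $\partial\Omega$ the gradient is a positive multiple of the chosen normal. There we have
\[
\partial_\nu|\nabla u|+k(\nabla u,\nu)=\Delta u-H|\nabla u|+k(\nu,\nu)|\nabla u|=-\theta|\nabla u| .
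\]
Every sphere in $\Omega$ bounds a ball, so by the maximum principle no regular level set has a spherical component. Thus $\chi(u^{-1}(t))\leq0$ for regular $t$. By Gauss-Bonnet and the coarea formula, \eqref{formula} becomes
\begin{multline*}
\int_{\Sigma\times\{0\}}\theta|\nabla u|\,dA-\int_{\Sigma\times\{1\}}\theta|\nabla u|\,dA\\
\geq\int_{\{\nabla u\neq0\}}\left(\frac{|\bar\nabla^2u|^2}{2|\nabla u|}+(\mu+J(\nu))|\nabla u|\right)dV-2\pi\int_0^1\chi(u^{-1}(t))\,dt .
\end{multline*}
The left side is nonpositive and each term on the right is nonnegative, so all of them vanish. In particular $|\nabla\log|\nabla u||\leq|k|$ wherever $\nabla u\neq0$. The set on which $\nabla u\neq 0$ is then closed as well as open, and is all of $\Omega$. Hence $u$ is smooth, and its level sets are diffeomorphic to $\Sigma$ and have Euler characteristic zero.
\end{proof}

Let $T\subset M$ be a MOTS which is a torus. We say that a MOTS \emph{spirals onto $T$ from the outside} if it is the normal graph, over a half-cylinder in an infinite cyclic cover of $T$, of a positive function which tends to zero at infinity with all of its derivatives. Spiraling from the inside is defined using negative functions. Let $\Gamma_T$ be the image of $\pi_1(T)$ in $\pi_1(M)$, and let $M_T$ be the associated cover. The torus lifts homeomorphically to a torus $\widehat T\subset M_T$. This lift separates, because every loop in $M_T$ is homologous to a loop in $\widehat T$.

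\begin{prop}\label{spiral}
Let $(M,g,k)$ be untrapped with $\mu\geq|J|$. If a MOTS spirals onto $T$ from one side, then the corresponding side of $\widehat T$ in $M_T$ has compact closure.
\end{prop}

\begin{proof}
By symmetry we may treat the outside. Assume that its closure is not compact, and take a leaf $T_t$ from Lemma \ref{local} with $t>0$ small. It cannot have $\theta<0$, for then its lift would be a Penrose surface. So $\theta\geq0$ on $T_t$. Proposition \ref{band} gives a function $u$ satisfying \eqref{rigid} on the collar between $T$ and $T_t$, with $u=0$ on $T$.

Let $C$ be the spiraling half-cylinder, with normal $\nu_C$. After discarding a compact part we may assume that it lies in the collar, and that $\langle\nabla u,\nu_C\rangle>0$. Then $u>0$ on $C$ and $u\to0$ at infinity. Since $\nabla^2u=-k|\nabla u|$ and $H=-\Tr_Ck$,
\[
\Delta_Cu=\Tr_C\nabla^2u-H\langle\nabla u,\nu_C\rangle=H\left(|\nabla u|-\langle\nabla u,\nu_C\rangle\right)=\frac{H\,|\nabla_Cu|^2}{|\nabla u|+\langle\nabla u,\nu_C\rangle} .
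\]
Thus $\Delta_Cu\leq A|\nabla_Cu|^2$ for some constant $A>0$, and $v=1-e^{-Au}$ is a positive superharmonic function on $C$ which tends to zero. Choose $0<b<\min_{\partial C}v$. Then $w=\max(b-v,0)$ is bounded, subharmonic, and zero near $\partial C$, so
\[
\int_C\psi^2|\nabla w|^2\leq4\int_Cw^2|\nabla\psi|^2
\]
for all compactly supported $\psi$. The surface $C$ is bi-Lipschitz to a flat half-cylinder. Hence there are cutoff functions $\psi\to1$ for which the right side tends to zero. It follows that $w\equiv0$, which is impossible since $w\to b$ at infinity.
\end{proof}

\section{Existence of Equivariant Level Sets}\label{sec4}

Let $\alpha\in H^1(M;\Z)$ be primitive, and let $\wM$ be the associated infinite cyclic cover with generator $\tau$. Choose a smooth function $\rho$ on $\wM$ with $\rho\circ\tau=\rho+1$, whose differential represents $\alpha$. The two ends of $\wM$, where $\rho\to-\infty$ and $\rho\to+\infty$, will be called left and right. By a \emph{region} we mean a closed 3-dimensional submanifold with smooth boundary, allowing $\emptyset$ and $\wM$. Here closed is meant as a subset, and boundaries carry the outward normal.

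On a regular level set $\Sigma$ of a function $u$ we have $\Tr_\Sigma\bar\nabla^2u=\theta|\nabla u|$. This suggests solving
\begin{equation}\label{degenerate}
\Tr_\Sigma\bar\nabla^2u=\delta(u-\rho)|\nabla u|,\qquad u\circ\tau=u+1,
\end{equation}
for small $\delta>0$. The advantage of using level sets of one equivariant function is that they are ordered by $\tau$.

\begin{prop}\label{levels}
For each $\delta\in(0,1]$ there are $s_\delta\in[0,1]$ and a region $E_\delta\subset\wM$ with the following properties.
\begin{enumerate}
\item $\partial E_\delta$ is compact, $E_\delta$ contains the left end, and its complement contains the right end. Both $E_\delta$ and its complement are connected.
\item $\theta=\delta(s_\delta-\rho)$ on $\partial E_\delta$.
\item $E_\delta\subset\tau E_\delta$.
\item There are constants $r_0>0$ and $C_m$, independent of $\delta$, such that within distance $r_0$ of each of its points $\partial E_\delta$ is a single graph over its tangent plane, with $C^m$ norm at most $C_m$ for every $m$.
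\end{enumerate}
\end{prop}

\begin{proof}
For $\varepsilon\in(0,1]$ set $W=\sqrt{\varepsilon^2+|\nabla u|^2}$, and consider the regularization
\begin{equation}\label{regular}
\dv\left(\frac{\nabla u}{W}\right)+\Tr_gk-\frac{k(\nabla u,\nabla u)}{W^2}=\delta(u-\rho).
\end{equation}
This is an elliptic equation for $w=u-\rho$ on the closed manifold $M$. Below $C$ denotes constants depending only on $(M,g,k)$ and $d\rho$.

We begin with a priori estimates. For $s\in\R$ consider the graph $\mathcal G=\{\varepsilon z+u=s\}$ in $(\wM\times\R,g+dz^2)$, with unit normal $\mathbf{N}=W^{-1}(\nabla u+\varepsilon\partial_z)$. Extend $k$ trivially to the product. Then \eqref{regular} reads
\begin{equation}\label{graph}
H_{\mathcal G}+\Tr_gk-k(\mathbf{N},\mathbf{N})=\delta(s-\varepsilon z-\rho).
\end{equation}
Let $\Theta=\langle\mathbf{N},\partial_z\rangle=\varepsilon/W$, and let $Y=\partial_z-\Theta\mathbf{N}$ be the tangential part of $\partial_z$. Since $\partial_z$ is parallel,
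\[
\nabla_Y\mathbf{N}=\nabla_{\mathcal G}\Theta,\qquad\Delta_{\mathcal G}\Theta+\left(|II|^2+\Ric(\mathbf{N},\mathbf{N})\right)\Theta=Y(H_{\mathcal G}).
\]
Now $Y(z)=1-\Theta^2$, while $k$ and $\rho$ are independent of $z$. Differentiating \eqref{graph} therefore gives
\[
\Delta_{\mathcal G}\Theta\leq C\Theta+2k(\nabla_{\mathcal G}\Theta,\mathbf{N})-\delta\varepsilon(1-\Theta^2).
\]
The function $\Theta$ descends to $M$. At its minimum we find $\delta|\nabla u|^2/W\leq C$, and so $\delta W\leq C$ everywhere. Integrating \eqref{regular} over $M$ bounds the average of $\delta w$. Hence
\begin{equation}\label{bounds}
\delta|\nabla u|+\delta|u-\rho|\leq C .
\end{equation}

The same estimates hold with $(k,\rho)$ replaced by $(\sigma k,\sigma\rho)$, $\sigma\in[0,1]$, and $w=0$ is a solution when $\sigma=0$. The linearized operator is invertible, since its zeroth order coefficient is $-\delta$. The H\"older gradient estimate and Schauder theory \cite{GT} allow the continuity method to be applied, and yield a smooth solution $u_\varepsilon$.

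By \eqref{bounds}, along a sequence $\varepsilon\to0$ the functions $u_\varepsilon-\rho$ converge uniformly to $u-\rho$, where $u$ is Lipschitz and $u\circ\tau=u+1$. Choose $s=s_\delta\in[0,1]$ such that $\{u=s\}$ has measure zero. The unit vector field $\mathbf{N}$ is defined on all of $\wM\times\R$, and $|\dv\mathbf{N}|\leq\Lambda$ with $\Lambda$ independent of $\varepsilon$ and $\delta$. By the divergence theorem, the sets $V=\{\varepsilon z+u_\varepsilon<s\}$ are \emph{$\Lambda$-almost minimizing}. This means that their perimeters satisfy
\[
P(V;O)\leq P(V';O)+\Lambda\operatorname{vol}(V\triangle V')
\]
whenever $V\triangle V'$ is compactly contained in the bounded open set $O$.

We use the standard theory of such sets, see \cite[Appendix A]{Eichmair} and \cite[Part III]{Maggi}. In dimension at most 7, a sequence of $\Lambda$-almost minimizing sets subconverges in $L^1_{loc}$ to another one. The limit has an embedded $C^{1,a}$ boundary for some $a>0$, and the boundaries converge locally as single sheeted $C^{1,a}$ graphs. Here the limit is $\{u<s\}\times\R$ up to measure zero, and \eqref{graph} improves the convergence to be smooth. We obtain a region $E$ with
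\[
\{u<s\}\subset E\subset\{u\leq s\},\qquad\theta=\delta(s-\rho)\ \text{ on }\ \partial E .
\]
This gives (2). It also gives (3), since $\{u\leq s\}\subset\{u<s+1\}=\tau\{u<s\}$. By \eqref{bounds}, the first sentence of (1) holds and $\theta$ is bounded independently of $\delta$. If (4) failed along a sequence, we could translate the offending points into a fixed compact set by powers of $\tau$. Applying the same compactness theorem to the translates of the sets $E\times\R$ would give a contradiction.

It remains to arrange connectedness. Replace $E$ by its component containing the left end. Then add to it all components of the complement except the one containing the right end. These operations preserve inclusions and commute with $\tau$. Their only effect on the boundary is to discard some of its components, so the other properties persist.
\end{proof}

\section{Controlling the Limiting Level Sets}\label{sec5}

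We next let $\delta\to0$. The surfaces $\partial E_\delta$ may become arbitrarily long, and the aim of this section is to show that the resulting degeneration is incompatible with the topologies of interest. The dual class of a surface is taken to count crossings in the direction of its normal.

\begin{theorem}\label{existence}
Let $(M,g,k)$ be untrapped with $\mu\geq|J|$. Suppose that $b_1(M)\geq2$, or that $M$ is a torus bundle over $S^1$ with Anosov monodromy. Then for each primitive $\alpha\in H^1(M;\Z)$, some finite cyclic cover of $M$ contains a closed connected nonseparating MOTS whose dual class is not a negative multiple of the pullback of $\alpha$.
\end{theorem}

The cover is allowed to be trivial. For the rest of the section we assume that the conclusion fails for some $\alpha$, and use the notation of Section \ref{sec4}.

\subsection{The limiting family}

Let $\mathcal X$ be the closure in $L^1_{loc}$ of the collection of all regions $\tau^jE_\delta$. By Proposition \ref{levels}(4) it is a compact metric space of regions, and convergence in $\mathcal X$ implies smooth local convergence of the boundaries with multiplicity one. Choose $\delta_i\to0$ such that $E_{\delta_i}$ converges to a region $E_0$, and such that the orbits $\{\tau^jE_{\delta_i}\}_{j\in\Z}$ converge in the Hausdorff distance to a compact set $\cE\subset\mathcal X$.

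Every $E\in\cE$ is the limit of a sequence $\tau^{j_i}E_{\delta_i}$, and every subsequential limit of such a sequence belongs to $\cE$. Thus $\cE$ is invariant under $\tau$ and is totally ordered by inclusion, with $E\subset\tau E$. The monotone limits
\[
E^\pm=\lim_{j\to\pm\infty}\tau^jE
\]
belong to $\cE$ and are fixed by $\tau$. Call $E$ \emph{proper} if it is neither $\emptyset$ nor $\wM$. On $\partial(\tau^jE_\delta)$ we have $\theta=\delta(s_\delta+j-\rho)$. Therefore the boundary of a proper member has constant null expansion
\[
c(E)=\lim_{i\to\infty}\delta_ij_i .
\]
The function $c$ is continuous and $\tau$-invariant on proper members, and $c(E)<c(F)$ implies $E\subset F$.

\begin{lemma}\label{noncompact}
The region $E_0$ is proper and $c(E_0)=0$. No member of $\cE$ has a compact boundary component.
\end{lemma}

\begin{proof}
By Proposition \ref{levels}(1), each component of $\partial E_\delta$ is crossed exactly once by some path joining the two ends, and so is essential. By Lemma \ref{essential}, $\theta$ vanishes somewhere on it. Hence it meets the compact set $\{0\leq\rho\leq1\}$. This proves the first statement.

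If a member of $\cE$ had a compact boundary component, there would be components of $\partial E_{\delta_i}$ with bounded diameter. These remain in a compact set, and subconverge to a closed connected MOTS $C$ over which they are graphs. If they are all of $\partial E_{\delta_i}$, then $C$ separates the two ends with its normal pointing to the right. Otherwise they do not separate $\wM$, since $E_{\delta_i}$ and its complement are connected, and so some loop in $\wM$ crosses $C$ exactly once. For large $m$ the surface $C$ embeds in $\wM/\tau^m$ and does not separate it. In the first case its dual class is a positive multiple of the pullback of $\alpha$. In the second case it is nonzero on a loop on which $\alpha$ vanishes. Both contradict our standing assumption.
\end{proof}

Let $F\in\cE$ be proper with $\tau F=F$ and $c(F)=0$. Then $\partial F$ descends to a closed embedded MOTS in $M$, whose components will be called \emph{walls}.

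\begin{lemma}\label{walls}
Each wall is a separating torus, and $\alpha$ does not vanish on its fundamental group. Two walls are either disjoint, or equal with the same normal.
\end{lemma}

\begin{proof}
Let $T$ be a wall and let $\widetilde T\subset\partial F$ be a component of its preimage. By Lemma \ref{noncompact} this is an infinite cyclic cover of $T$, and $\alpha$ is nontrivial on $T$. The dual class of $T$ vanishes on $T$, so it is not a nonzero multiple of $\alpha$. Our standing assumption then forces $T$ to separate. The last assertion follows from (F1), since $\cE$ is totally ordered.

It remains to determine the genus. Write $F=\lim F_i$ with $F_i=\tau^{j_i}E_{\delta_i}$, so that also $F=\lim\tau F_i$. Over a smooth compact domain $D\subset\widetilde T$, the boundaries of $F_i$ and $\tau F_i$ are graphs of functions $f_i\leq f_i'$ which tend smoothly to zero. Subtracting their equations gives
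\[
L_i(f_i'-f_i)=\delta_i>0,
\]
where $L_i$ are linear elliptic operators whose coefficients converge smoothly to those of \eqref{L}. So $f_i'-f_i$ is a positive supersolution, and the principal Dirichlet eigenvalue of $L_i$ on $D$ is nonnegative. By continuity of this eigenvalue the same holds for $L$. There is then a function $\varphi>0$ in the interior of $D$ with $L\varphi\geq0$. As in \cite{GallowaySchoen}, set $Z=X-\nabla\log\varphi$ and use $\mu\geq|J|$ to find
\[
0\leq\varphi^{-1}L\varphi\leq\dv Z-|Z|^2+K .
\]
Multiplying by $\psi^2$ and integrating by parts yields
\[
\int_{\widetilde T}\left(|\nabla\psi|^2+K\psi^2\right)dA\geq0\qquad\text{for all }\psi\in C^\infty_c(\widetilde T).
\]
Take $\psi=\zeta(\rho/R)$ for a fixed nonzero $\zeta\in C_c^\infty(\R)$. The first term is $O(R^{-1})$, and the second is $bR\chi(T)+O(1)$ for some constant $b>0$. Hence $\chi(T)\geq0$. Since $T$ is orientable and $\alpha|_T\neq0$, it is a torus.
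\end{proof}

\begin{lemma}\label{marginal}
We have $c(E)=0$ for every proper $E\in\cE$.
\end{lemma}

\begin{proof}
By symmetry it suffices to rule out $c(E)>0$. For $0<b<c(E)$, let $F_b\in\cE$ be a subsequential limit of $\tau^{\lfloor b/\delta_i\rfloor}E_{\delta_i}$. Then $E_0\subset\tau^jF_b\subset E$ for all $j$. Therefore $F_b^+$ is proper and $\tau$-invariant, with $c(F_b^+)=b$. As $b\downarrow0$ these regions decrease to a proper invariant member $F\supset E_0$ with $c(F)=0$.

Let $T$ be a wall of $F$. For small $b$, a component of $\partial F_b^+$ descends to a graph over $T$ which lies on its outer side and has $\theta=b$. By (F1) the graph is disjoint from $T$. The two tori bound a band with $\theta=0$ on the inner boundary and $\theta>0$ on the outer boundary. This contradicts Proposition \ref{band}.
\end{proof}

\subsection{The gaps between walls}

Walls exist. Otherwise $E_0^-=\emptyset$ and $E_0^+=\wM$, which would make $\partial E_0$ compact. By compactness of $\cE$, every sequence of walls subconverges smoothly to a wall. In particular their union $\mathcal W\subset M$ is compact. Moreover, by Lemma \ref{walls}, any wall passing sufficiently close to a given wall $T$ is a small graph over $T$.

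\begin{lemma}\label{gap}
Let $Q$ be the closure of a component of $M\setminus\mathcal W$. Then $Q$ is a compact submanifold bounded by walls. For each boundary wall $T$, the group $\Gamma_T$ has finite index in the image of $\pi_1(Q)$ in $\pi_1(M)$.
\end{lemma}

\begin{proof}
Let $x\in\wM$ lie over a point of the component. For each $i$ there is $j_i$ with $x\in\tau^{j_i+1}E_{\delta_i}\setminus\tau^{j_i}E_{\delta_i}$. A subsequential limit $E\in\cE$ of $\tau^{j_i}E_{\delta_i}$ satisfies $x\in\tau E\setminus\inte E$. By Lemma \ref{marginal} the surface $\partial E$ is a MOTS, and $\partial E^\pm$ are unions of lifts of walls. Thus $x$ lies in the open invariant set
\[
O=\inte E^+\setminus E^- .
\]
An invariant member of $\cE$ is comparable with $E$, so it is either contained in $E^-$ or contains $E^+$. Hence $O$ does not meet the preimage of $\mathcal W$, while $\partial O$ is contained in this preimage. It follows that $Q$ is the closure of a component of $O/\tau$. Each wall meeting $Q$ comes from exactly one of $\partial E^-$ and $\partial E^+$. The set $Q$ lies outside the wall in the first case, and inside it in the second. This proves the first statement.

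Suppose that $T\subset\partial Q$ comes from $\partial E^-$, the other case being symmetric. Let $\widetilde T$ be a component of its preimage. Since $\tau^{-j}E\to E^-$ as $j\to\infty$, over the right end of $\widetilde T$ the surface $\partial E$ contains the graph of a function $f\geq0$ which tends to zero with all derivatives. If $f$ vanished somewhere, then (F1) would give $\widetilde T\subset\partial E$. As $\widetilde T$ is invariant under a nontrivial power of $\tau$, we would then have $\widetilde T\subset\partial E^+$, which is not the case. So $f>0$, and $\partial E$ spirals onto $T$ from the outside.

By Proposition \ref{spiral}, the outside of $\widehat T$ in $M_T$ has compact closure. The component of the preimage of $Q$ adjacent to $\widehat T$ is therefore compact. Its degree over $Q$ is the index in question.
\end{proof}

\subsection{Proof of Theorem \ref{existence}}

Let $T$ be a wall. If other walls accumulate on $T$ from the outside, let $T^+$ be one of them which is very close to $T$. Otherwise set $T^+=T$. Define $T^-$ in the same way on the inside, and let $P_T$ be the closed, possibly degenerate, product region between $T^-$ and $T^+$. Every wall meeting $P_T$ is a graph contained in $P_T$, and every wall sufficiently near $T$ lies in $P_T$. By compactness, finitely many of the sets $P_T$ contain all walls. Cut $M$ along the corresponding tori $T^\pm$.

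If the interior of a resulting piece contains a wall, then the piece lies between two graphs in some $P_T$ and is a product $T^2\times[0,1]$. Any other piece is as in Lemma \ref{gap}. In both cases, the image in $\pi_1(M)$ of the fundamental group of each boundary torus has finite index in that of the piece. The tori separate, so the dual graph of the decomposition is a tree. By van Kampen's theorem, with base points chosen along this tree, $\pi_1(M)$ is generated by the images of the groups of the pieces. These are all commensurable with $\Gamma=\Gamma_T$, for a fixed cutting torus $T$. This has two consequences.

First, $H_1(T;\mathbb Q)\to H_1(M;\mathbb Q)$ is surjective. Since $T$ bounds a compact oriented submanifold, this map has a nontrivial kernel. Therefore $b_1(M)\leq1$, and by hypothesis $M$ is a torus bundle with Anosov monodromy $A$.

Second, $\gamma\Gamma\gamma^{-1}$ is commensurable with $\Gamma$ for every $\gamma\in\pi_1(M)$, because the elements with this property form a subgroup containing the generators. Now $\pi_1(M)=\Z^2\rtimes_A\Z$, and $\alpha$ is up to sign the projection to $\Z$. The group $\Gamma$ is abelian and $\alpha$ does not vanish on it. No nontrivial power of $A$ fixes a nonzero vector, so $\Gamma\cap\Z^2=0$, and $\Gamma$ is generated by an element $h$ with $\alpha(h)\neq0$. For $0\neq v\in\Z^2$, commensurability gives $vh^mv^{-1}=h^n$ with $m\neq0$. Applying $\alpha$ shows that $m=n$. Hence a nontrivial power of $A$ fixes $v$, a contradiction. \qed

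\section{Reduction to Torus Bundles}\label{sec6}

We now begin the proof of Theorem \ref{main}. The hypotheses pass to finite covers, and the conclusions descend from them. If $\pi_1(M)$ is finite then $M$ is covered by $S^3$, by the Poincar\'e conjecture. Otherwise we use the following consequence of geometrization and the work of Agol \cite{Agol}, for which we refer to \cite{AFW}: a closed 3-manifold with infinite fundamental group has an orientable finite cover which is $S^2\times S^1$, or is a torus bundle with Anosov monodromy, or has $b_1\geq2$. For nontrivial connected sums other than $\R P^3\#\R P^3$ the last alternative holds, since by residual finiteness the fundamental group virtually surjects onto a nonabelian free group.

Assume that conclusion (1) fails. We may then suppose that $M$ satisfies the hypotheses of Theorem \ref{existence}, and these persist in finite cyclic covers. After passing to such a cover, $M$ contains a closed connected nonseparating MOTS $\Sigma$. By Proposition \ref{fiber}, $M$ cut along $\Sigma$ is $\Sigma\times[0,1]$. If $\Sigma$ were a sphere then $M$ would be $S^2\times S^1$. So $\Sigma$ has positive genus, and Proposition \ref{band} applies to the cut manifold. We conclude that $M$ is a torus bundle, whose fibers are the level sets of a function $u$ satisfying \eqref{rigid} on the cut manifold.

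To interpret this, equip $TM\oplus\R\mathbf{n}$ with the Lorentzian metric in which $\mathbf n$ is a unit timelike vector orthogonal to $TM$, and with the metric connection
\[
D_X(Y+a\mathbf{n})=\nabla_XY+a\,k(X,\cdot)^\sharp+\left(X(a)+k(X,Y)\right)\mathbf{n}.
\]
For a slice of a spacetime, this is the restriction of the Levi-Civita connection. The equation $\bar\nabla^2u=0$ gives $X|\nabla u|=-k(X,\nabla u)$, and so $\nabla u+|\nabla u|\mathbf{n}$ is a parallel null section. The unit normal $\nu$ of the fibers is continuous across $\Sigma$. Hence the null line field spanned by $\nu+\mathbf{n}$ is parallel on all of $M$, and is annihilated by the curvature of $D$. We record the outcome.

\begin{prop}\label{null}
Let $(M,g,k)$ be closed, connected, oriented, and untrapped with $\mu\geq|J|$, and suppose that $M$ is not $S^2\times S^1$. Then each closed connected nonseparating MOTS is a fiber of a torus fibration of $M$ over $S^1$. The unit normal $\nu$ of the fibers, chosen to agree with that of the MOTS, satisfies $\mu+J(\nu)=0$. The line field $\R(\nu+\mathbf{n})$ is parallel and is annihilated by the curvature of $D$.
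\end{prop}

\section{The Case of Rigidity}\label{sec7}

In this section a second parallel null direction is produced. This will show that the data are flat, and complete the proofs of the results in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Continue with $M$ and $\Sigma$ as in Section \ref{sec6}, and write $\nu_1$ for the normal of the fibers. Apply Theorem \ref{existence} with $\alpha$ equal to minus the dual class of $\Sigma$. After passing to a further finite cover and pulling back $\nu_1$, we obtain a nonseparating MOTS $\Sigma'$ whose dual class is not a positive multiple of the class of the first fibration. Let $\nu_2$ be the normal field given by Proposition \ref{null} for $\Sigma'$.

If $\nu_1=\nu_2$ at one point then they agree everywhere, since both null line fields are parallel. Then $\Sigma'$ would be a component of a fiber of the first fibration with the same normal, contrary to its choice. So $\nu_1\neq\nu_2$ at every point. On the other hand, $\mu+J(\nu_a)=0$ and $\mu\geq|J|$ imply $J^\sharp=-\mu\nu_a$ for $a=1,2$. It follows that $\mu=|J|=0$.

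Let $e_1,e_2$ be a local orthonormal frame for the spacelike plane orthogonal to $\nu_1+\mathbf{n}$ and $\nu_2+\mathbf{n}$. Let $e^a$ be the restriction of $\langle e_a,\cdot\rangle$ to $TM$. These 1-forms are independent, since the plane does not contain $\mathbf{n}$. The curvature $\mathcal R$ of $D$ is skew and annihilates both null directions, so
\[
\mathcal R(X,Y)Z=\omega(X,Y)\left(e^2(Z)e_1-e^1(Z)e_2\right),\qquad X,Y,Z\in TM,
\]
for some 2-form $\omega$ which determines $\mathcal R$. As $k$ is symmetric we have $D_XY-D_YX=[X,Y]$, and the first Bianchi identity holds. This gives $\omega\wedge e^1=\omega\wedge e^2=0$, and so $\omega=\kappa\,e^1\wedge e^2$. In an orthonormal frame $X_i$ of $TM$ the Gauss equation reads
\[
0=2\mu=\sum_{i,j}\langle\mathcal R(X_i,X_j)X_j,X_i\rangle=\kappa\sum_{i,j}\left(e^1\wedge e^2(X_i,X_j)\right)^2 .
\]
Therefore $\kappa=0$ and $D$ is flat. On the universal cover choose a parallel orthonormal frame of $TM\oplus\R\mathbf{n}$. The components of the inclusion of $TM$ in this frame are closed 1-forms. They integrate to an isometric immersion into Minkowski space with second fundamental form $k$.

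It remains to identify $M$. Locally we may take $e_1,e_2$ to be parallel, so that $e^1=dx$ and $e^2=dy$ for functions $x,y$. The tangent planes of the first fibration are orthogonal to $\nu_1+\mathbf{n}$, and so the induced metric on its fibers is $dx^2+dy^2$. The vector field $\nu_1-\nu_2$ is transverse to these fibers and annihilates $dx$ and $dy$. Its first return map is therefore an isometry of a flat torus, and acts with finite order on homology. Hence $M$ is finitely covered by $T^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} and Theorem \ref{spacetime}]
The spacetime is diffeomorphic to $\R\times M$, with each slice a spacelike Cauchy surface \cite{BernalSanchez}. Each cover of a spacelike Cauchy surface is a Cauchy surface for the corresponding cover of $\mathcal M$, and null completeness and the null energy condition lift to covers. By Penrose's theorem, if these two conditions hold then every spacelike Cauchy surface is untrapped. Theorem \ref{main} now gives Corollary \ref{cor}, as well as the topological statement in Theorem \ref{spacetime}.

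Suppose, in the setting of Theorem \ref{spacetime}, that $M$ is finitely covered by $T^3$. Then conclusion (2) of Theorem \ref{main} holds on every slice. Thus $G(\mathbf{n},\mathbf{n})=0$ at each point, and the dominant energy condition forces $G=0$. In addition, the spacetime curvature operator vanishes on pairs of vectors tangent to the slices. The remaining components of the curvature are then determined by the Ricci tensor, which is zero. So $\mathbf{g}$ is flat. On the universal cover choose a frame of four parallel null vector fields. They commute, and they are complete since their integral curves are null geodesics. Their flows give a diffeomorphism from $\R^4$ in which the metric has constant coefficients. Hence the universal cover is Minkowski space.

Conversely, by geometrization a closed 3-manifold finitely covered by $S^3$, $S^2\times S^1$, or $T^3$ carries a metric $g$ locally isometric to the standard one. The spacetime $(\R\times M,-dt^2+g)$ is globally hyperbolic and geodesically complete. Its momentum density vanishes, its energy density is the sum of the three principal sectional curvatures of $g$, and its principal pressures are the negatives of these curvatures. As the curvatures are nonnegative, the dominant energy condition holds.
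\end{proof}

\end{document}
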